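\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Lattice points in rotated smooth domains]{Lattice points in rotated domains with arbitrary smooth boundary}
\author{Claude}
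\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lattice point problem for dilates of a bounded domain in $\R^n$ with smooth boundary, with no hypothesis of convexity, curvature, or genericity. We show that for almost every rotation the remainder is $O(\lambda^{n-2+2/(n+1)-\delta})$, where $\delta>0$ depends only on $n$. This extends to all domains and all dimensions, with a power saving, a theorem proved by Colin de Verdi\`ere for generic domains of dimension at most seven. We also show that Randol's maximal function lies in $L^p$ for every $p<2$, that it need not lie in $L^2$, and that it lies in $L^p$ for some $p>2$ when the boundary is analytic. The proofs rest on a mean value inequality for oscillatory integrals with polynomial phase.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subseteq\R^n$, with $n\geq2$, be a bounded domain with $C^\infty$ boundary. For $\lambda\geq1$, $\rho\in\SO(n)$, and $t\in\R^n$, the \emph{lattice remainder} of $D$ is
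\[
R(\lambda,\rho,t)=\#\bigl(\Z^n\cap(\lambda\rho D+t)\bigr)-\lambda^n\vol(D).
\]
Through Poisson summation, its size is tied to the decay of the Fourier transform $\widehat{\one_D}$. When $D$ is convex with positive Gaussian curvature, one has $\widehat{\one_D}(\zeta)=O(|\zeta|^{-(n+1)/2})$, and this gives the estimate of Hlawka \cite{Hlawka}:
\begin{equation}\label{e:Hlawka}
R(\lambda,\rho,t)=O\bigl(\lambda^{n-2+\frac2{n+1}}\bigr).
\end{equation}

Both estimates can fail once the curvature is allowed to vanish. A flat piece of boundary with rational normal already produces a remainder of order $\lambda^{n-1}$. Randol \cite{Randol1,Randol2} found that one can hope to recover \eqref{e:Hlawka} for almost every $\rho$, by proving integrability of the \emph{maximal function}
\[
M_D(\omega)=\sup_{r>0}\,r^{\frac{n+1}2}\bigl|\widehat{\one_D}(r\omega)\bigr|,\qquad\omega\in S^{n-1}.
\]
He established this integrability for planar domains of finite type and for convex domains with analytic boundary, and Svensson \cite{Svensson} treated smooth convex domains. More recently, Guo \cite{Guo} obtained a power saving over \eqref{e:Hlawka} for almost every rotation of a convex domain of finite type, and of a smooth convex domain in the plane.

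Without convexity, the height functions on the boundary can have arbitrarily complicated critical points. Colin de Verdi\`ere \cite{CdV} proved \eqref{e:Hlawka} for almost every rotation of a \emph{generic} domain of dimension $n\leq7$. The bound on $n$ comes from the classification of singularities, on which his uniform estimates for oscillatory integrals depend; see \cite[Chapter 6]{AGV}. For all smooth domains, Varchenko \cite{Varchenko} proved that the \emph{average} of $|R|$ over rotations satisfies \eqref{e:Hlawka}, using an $L^2$ estimate for $\widehat{\one_D}$ on each sphere (see also \cite{BHI}). This controls one value of $\lambda$ at a time, and does not produce a rotation for which \eqref{e:Hlawka} holds for all $\lambda$. To our knowledge, it has remained open whether \eqref{e:Hlawka} holds for almost every rotation of an arbitrary smooth domain.

In this paper we answer this question, with an exponent smaller than that of \eqref{e:Hlawka}.

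\begin{thmx}\label{thmx:lattice}
For each $n\geq2$ there is $\delta=\delta(n)>0$ with the following property. For every bounded domain $D\subseteq\R^n$ with $C^\infty$ boundary, there is a function $C_D\in L^1(\SO(n))$ such that
\[
|R(\lambda,\rho,t)|\leq C_D(\rho)\,\lambda^{n-2+\frac2{n+1}-\delta}\qquad\text{for all $\lambda\geq1$ and $t\in\R^n$.}
\]
\end{thmx}

\noindent In particular, $C_D(\rho)$ is finite for almost every $\rho$, and one null set of rotations serves for all dilations and translations.

\begin{rmk}
The remainder of a ball centered at the origin is not $o(\lambda^{n-2})$, because the number of lattice points changes only when $\lambda^2$ crosses an integer. So no $\delta>2/(n+1)$ is possible. We have not optimized $\delta$, and we claim no improvement of the exponents known for convex domains.
\end{rmk}

Our second result determines the range of exponents for which Randol's maximal function is integrable on all smooth domains.

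\begin{thmx}\label{thmx:Randol}
Let $D\subseteq\R^n$ be a bounded domain with $C^\infty$ boundary.
\begin{enumerate}
\item We have $M_D\in L^p(S^{n-1})$ for every $1\leq p<2$.
\item If the Gaussian curvature of $\partial D$ nowhere vanishes to infinite order, then $M_D\in L^p(S^{n-1})$ for some $p>2$.
\end{enumerate}
\end{thmx}

\noindent The hypothesis in (2) holds whenever $\partial D$ is real analytic, so convexity can be dropped from the main theorem of \cite{Randol2}. Part (1) fails for $p=2$, already in the plane (see Example \ref{eg:sharp}).

Neither proof uses any classification of critical points. Instead, we bound the supremum of an oscillatory integral over a dyadic range of frequencies by an average, to which Plancherel's theorem applies. We write $e(x)=\exp(2\pi ix)$.

\begin{thmx}\label{thmx:mean}
Let $P,A,Q$ be real polynomials on $\R^m$ of degree at most $d$, let $U\subseteq\R^m$ be a cube, and set
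\[
I(s)=\int_{\{x\in U\,:\,|Q(x)|\leq1\}}e(sP(x))A(x)\,dx.
\]
For every integer $k\geq2$ there is a constant $C_0$, depending only on $m$, $d$, and $k$, such that
\[
\sup_{T\leq s\leq2T}|I(s)|\leq C_0\int_\R|I(Tr)|\min\{|r|^k,|r|^{-k}\}\,dr\qquad\text{for all $T>0$.}
\]
\end{thmx}

\noindent The proof builds on the stationary set method of Basu, Guo, Zhang, and Zorin-Kranich \cite{BGZZ}. They use o-minimality to show that the volume of a slab $\{y\leq sP\leq y+1\}$ changes monotonicity in $y$ a bounded number of times, and so bound an oscillatory integral by the largest such volume. Such a bound cannot detect decay faster than $s^{-1}$. We replace the slab by a kernel with vanishing moments, which preserves the cancellation. To pass from polynomials to smooth functions we use Taylor approximation on small cubes, in the manner of Yomdin \cite{Yomdin1,Yomdin2}.

\subsection*{Organization}
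Section~\ref{sec:prelim} sets up notation and states the results we quote. Section~\ref{sec:mean} proves Theorem~\ref{thmx:mean} and derives a maximal estimate for smooth phases. Section~\ref{sec:decomp} splits the Fourier transform of a smooth measure on $\partial D$ into a nondegenerate part and an error that is small on average. Section~\ref{sec:Randol} proves Theorem~\ref{thmx:Randol} and its sharpness, and Section~\ref{sec:lattice} proves Theorem~\ref{thmx:lattice}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The basic set-up}\label{s:setup}
We put $m=n-1$ and $\Sigma=\partial D$. We write $\sigma$ for surface measure, $\bn$ for the outward unit normal, and $K$ for the Gaussian curvature. The Fourier transform is $\widehat f(\zeta)=\int e(-x\cdot\zeta)f(x)\,dx$.

A parameter $\eta$ will range over $(0,\eta_0]$, where $\eta_0$ is small in terms of the fixed data. Constants implicit in $\lesssim$ and $O(\cdot)$, and small constants $c$, may depend on $D$, on fixed smooth functions, and on exponents such as $\eps$ and $p$. They never depend on $\eta$, on a frequency, or on $\lambda,\rho,t$. In an expression $\eta^{-C}$, the exponent $C\geq1$ \emph{depends only on $n$}; it may increase from line to line.

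For a real function $u\in C^\infty(\Sigma)$, we define
\[
F_u(\zeta)=|\zeta|^{m/2}\int_\Sigma e(-x\cdot\zeta)u(x)\,d\sigma(x).
\]
The divergence theorem gives
\begin{equation}\label{e:div}
\widehat{\one_D}(\zeta)=\frac{i}{2\pi}\,|\zeta|^{-\frac{n+1}2}\sum_{l=1}^n\frac{\zeta_l}{|\zeta|}F_{\bn_l}(\zeta).
\end{equation}

By a partition of unity, $u\sigma$ is a finite sum of measures each of which is, after a permutation of coordinates, the image of $a(x)\,dx$ under $x\mapsto(x,\varphi(x))$, where $a,\varphi\in C_c^\infty(\R^m)$ are real. We call $(\varphi,a)$ a \emph{chart}, and we set
\[
H=\det\varphi'',\qquad\varphi_\xi(x)=\varphi(x)-x\cdot\xi,\qquad I(s,\xi;f)=\int_{\R^m}e(s\varphi_\xi(x))f(x)\,dx.
\]
On $\supp a$ we have $|K|\leq|H|\lesssim|K|$.

Let $\Xi\subseteq\R^m$ be the ball of radius $2+2\sup|\nabla\varphi|$ about the origin. If
\begin{equation}\label{e:cone}
\zeta=s(\xi,-1),\qquad s>0,\quad\xi\in\Xi,
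\end{equation}
then the chart contributes $|\zeta|^{m/2}I(s,\xi;a)$ to $F_u(\zeta)$, and the complex conjugate to $F_u(-\zeta)$. On this cone, $s$ is comparable to $|\zeta|$, and $d\xi$ is comparable to spherical measure. If neither $\zeta$ nor $-\zeta$ is of the form \eqref{e:cone}, then the phase has gradient $\gtrsim|\zeta|$, and the chart contributes $O(|\zeta|^{-1})$ by integration by parts.

\subsection{Parametric integrals}
We need one fact from real geometry.

\begin{lem}\label{lem:monotone}
Let $g(z,y,x)$ be a real semialgebraic function on $\R^N\times\R\times\R^m$ that is integrable in $x$ for all $(z,y)$. There is an integer $M$ such that, for every $z$, the real line can be partitioned into at most $M$ points and intervals, on each of which $y\mapsto\int g(z,y,x)\,dx$ is monotone.
\end{lem}

\begin{proof}
By \cite[Theorem 1.3]{CM}, which extends \cite{CLR}, the integral is a finite sum of products of globally subanalytic functions of $(z,y)$ and logarithms of positive such functions. It is therefore definable in $\R_{\mathrm{an},\exp}$, which is o-minimal by \cite{vdDM}. In an o-minimal structure, the functions of a definable family are piecewise monotone, with a uniform bound on the number of pieces \cite[Chapter 3]{vdD}.
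\end{proof}

\subsection{Stationary phase and exponential sums}
We use stationary phase in the following uniform form \cite[Theorem 7.7.5]{Hormander}. Let a real phase $\Psi$ range over a bounded subset of $C^\infty(V)$, where $V\subseteq\R^m$ is an open ball. Suppose that $\Psi$ has a critical point $z_0$ with $|\nabla\Psi(z)|\geq|z-z_0|/2$ on $V$, and that $z_0$ and $\supp f$ lie in a fixed compact subset of $V$. Then for $s\geq1$,
\begin{equation}\label{e:SP}
\int e(s\Psi)f\,dz=s^{-m/2}\,\frac{e\bigl(s\Psi(z_0)+\frac18\sgn\Psi''(z_0)\bigr)}{|\det\Psi''(z_0)|^{1/2}}\,f(z_0)+O\bigl(s^{-m/2-1}\|f\|_{C^{2m+2}}\bigr).
\end{equation}

We also use van der Corput's fifth derivative test \cite[Theorem 5.13]{Titchmarsh}. If $g$ is real and smooth, and $0<\tau\leq|g^{(5)}|\leq B\tau$ on an interval $J$ of length at most $Y$, then
\begin{equation}\label{e:vdC}
\Bigl|\sum_{l\in J\cap\Z}e(g(l))\Bigr|\lesssim B^{1/8}Y\tau^{1/30}+Y^{7/8}\tau^{-1/30}+1,
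\end{equation}
with an absolute constant.

\section{The mean value inequality and a maximal estimate}\label{sec:mean}

In this section, we prove Theorem \ref{thmx:mean} and transfer it to smooth phases.

\subsection{Polynomial phases}

\begin{proof}[Proof of Theorem \ref{thmx:mean}]
Let $\psi$ be the $k$-fold convolution power of $\one_{[0,1/4]}-\one_{[-1/4,0]}$. It is continuous, compactly supported, and piecewise polynomial, and
\[
|\widehat\psi(r)|=\left(\frac{2\sin^2(\pi r/4)}{\pi|r|}\right)^k.
\]
Hence $|\widehat\psi(r)|\leq\min\{|r|^k,|r|^{-k}\}$ for all $r$, and $|\widehat\psi(r)|\geq(2\pi)^{-k}$ for $1\leq r\leq2$. Define
\[
G(y)=\int_{\{x\in U\,:\,|Q(x)|\leq1\}}\psi(TP(x)-y)A(x)\,dx.
\]
This is a real continuous function with compact support, and by Fubini's theorem,
\begin{equation}\label{e:Ghat}
\int_\R G(y)e(ry)\,dy=\widehat\psi(r)I(Tr).
\end{equation}

The integrand defining $G$, extended by zero, is a semialgebraic function of $x$, $y$, the vertices of $U$, and the coefficients of $TP$, $A$, and $Q$. By Lemma \ref{lem:monotone}, the total variation of $G$ is at most $2M\|G\|_\infty$, with $M=M(m,d,k)$. Integrating by parts in \eqref{e:Ghat}, we get
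\[
|I(Tr)|\leq(2\pi)^{k-1}\cdot2M\|G\|_\infty\qquad\text{for $1\leq r\leq2$.}
\]
On the other hand, Fourier inversion in \eqref{e:Ghat} gives $\|G\|_\infty\leq\int|\widehat\psi(r)||I(Tr)|\,dr$. The two inequalities prove the theorem.
\end{proof}

\subsection{Smooth phases}
Fix an even function $\vartheta\in C_c^\infty(\R)$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and is nonincreasing on $[0,\infty)$. Given a chart $(\varphi,a)$, we call
\[
a^\flat=a\cdot\vartheta(H/\eta)
\]
the \emph{degenerate part} of the amplitude. Its support has measure at most
\[
v(\eta)=\sigma\{x\in\Sigma:|K(x)|\leq2\eta\}.
\]

\begin{prop}\label{prop:max}
For every $\eps>0$ and $T\geq1$, we have
\[
\Bigl\|\sup_{T\leq s\leq2T}s^{m/2}|I(s,\xi;a^\flat)|\Bigr\|_{L^2(\Xi)}\lesssim T^\eps v(\eta)^{1/2}+\eta^{-1}T^{-1}.
\]
\end{prop}

\begin{proof}
We may assume that $\eps\leq1/2$. Tile $\R^m$ by cubes of side $T^{-\eps/m}$. There are $O(T^\eps)$ cubes $U$ meeting $\supp a$, of total volume $O(1)$. Let $\varphi_U,a_U,H_U$ be the Taylor polynomials of $\varphi,a,H$ of degree $d$ at the center of $U$. We choose $d=d(m,\eps)$ so large that all three errors are $O(T^{-m-2})$ on $U$. For $T\leq s\leq2T$, it follows that
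\begin{equation}\label{e:Taylor}
I(s,\xi;a^\flat)=\sum_U\int_Ue\bigl(s(\varphi_U-x\cdot\xi)\bigr)\,a_U\,\vartheta(H_U/\eta)\,dx+O(\eta^{-1}T^{-m-1}).
\end{equation}

Fix $U$. For $1\leq\tau\leq2$, set
\[
Z_\tau=\{x\in U:|H_U(x)|\leq\tau\eta\},\qquad I_\tau(s,\xi)=\int_{Z_\tau}e\bigl(s(\varphi_U-x\cdot\xi)\bigr)\,a_U\,dx.
\]
The term of \eqref{e:Taylor} indexed by $U$ is the average of $I_\tau(s,\xi)$ with respect to the probability measure $|\vartheta'(\tau)|\,d\tau$ on $[1,2]$. By Plancherel's theorem,
\[
\|I_\tau(s,\cdot)\|_{L^2(\R^m)}=|s|^{-m/2}\|a_U\|_{L^2(Z_\tau)}\qquad\text{for every $s\neq0$.}
\]
We apply Theorem \ref{thmx:mean} to $I_\tau(\cdot,\xi)$ with $k=m+2$. The constant does not depend on $U$, $\tau$, $\eta$, or $\xi$, so Minkowski's inequality yields
\[
\Bigl\|\sup_{T\leq s\leq2T}|I_\tau(s,\cdot)|\Bigr\|_{L^2(\R^m)}\lesssim\|a_U\|_{L^2(Z_\tau)}\int_\R|Tr|^{-m/2}\min\{|r|^k,|r|^{-k}\}\,dr\lesssim T^{-m/2}\|a_U\|_{L^2(Z_\tau)}.
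\]
By the Cauchy--Schwarz inequality, the average of $\|a_U\|_{L^2(Z_\tau)}$ over $\tau$ is at most
\[
\Bigl(\int_Ua_U^2\,\vartheta(H_U/\eta)\,dx\Bigr)^{1/2}\lesssim\bigl(v(\eta)+\eta^{-1}T^{-m-2}\bigr)^{1/2}\leq v(\eta)^{1/2}+\eta^{-1}T^{-3/2}.
\]
Summing over the $O(T^\eps)$ cubes completes the proof.
\end{proof}

\section{Decomposition of the Fourier transform}\label{sec:decomp}

In this section, we show that the degenerate part of a chart matters only for a small set of directions, and we evaluate the remaining part by stationary phase.

\subsection{Nearly critical values}
Fix a chart $(\varphi,a)$, and let
\[
B_\eta=\{\xi\in\R^m:|\xi-\nabla\varphi(x)|\leq\eta\text{ for some $x\in\supp a$ with }|H(x)|\leq2\eta\}.
\]
The next lemma is an elementary case of the quantitative Sard theorem of \cite{Yomdin1}.

\begin{lem}\label{lem:Sard}
We have $\vol(B_\eta)\lesssim\eta^{1/2}$.
\end{lem}

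\begin{proof}
Cover $\supp a$ by $O(\ell^{-m})$ cubes of side $\ell=\eta^{1/2}$. Suppose that a cube contains a point $x_0$ with $|H(x_0)|\leq2\eta$. On this cube, $\nabla\varphi$ is within $O(\ell^2)$ of its affine approximation at $x_0$. The latter maps the cube onto a parallelepiped of diameter $O(\ell)$ and volume at most $2\eta\ell^m$. The $O(\ell^2)$-neighborhood of this parallelepiped has volume $O(\ell^{m+1})$, and these neighborhoods cover $B_\eta$.
\end{proof}

Away from the degenerate points, $\nabla\varphi$ can be inverted with polynomial bounds.

\begin{lem}\label{lem:inverse}
There is $c>0$ with the following property. If $|H(x_0)|\geq\eta$, then on the ball $V=B(x_0,c\eta)$ we have
\[
\|\varphi''(x)^{-1}\|\lesssim\eta^{-1},\qquad|\nabla\varphi(x)-\nabla\varphi(x')|\gtrsim\eta|x-x'|.
\]
Moreover, if $|x-x_0|\leq c\eta/2$, then $\nabla\varphi(V)$ contains a ball of radius $\gtrsim\eta^2$ about $\nabla\varphi(x)$.
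\end{lem}

\begin{proof}
Let $A=\varphi''(x_0)$. Cramer's rule gives $\|A^{-1}\|\lesssim\eta^{-1}$. For small $c$, the map $A^{-1}\nabla\varphi$ therefore differs from the identity on $V$ by a map with Lipschitz constant at most $1/2$. All the assertions follow, the last by the contraction principle.
\end{proof}

\subsection{The nondegenerate part}
By a smooth partition of unity at scale $\eta^2$, we write
\[
a-a^\flat=\sum_ja_j,\qquad\sum_j|a_j|\leq|a|,\qquad|\partial^\alpha a_j|\lesssim\eta^{-2|\alpha|}.
\]
There are $O(\eta^{-2m})$ terms, and $a_j$ is supported in a ball $B(x_j,\eta^2)$ with $|H(x_j)|\geq\eta$. By Lemma \ref{lem:inverse}, $\nabla\varphi$ maps $V_j=B(x_j,c\eta)$ diffeomorphically onto an open set $\Omega_j\subseteq\Xi$. Let $y_j\colon\Omega_j\to V_j$ be the inverse, and for $\xi\in\Omega_j$ put
\[
g_j(\xi)=\varphi_\xi(y_j(\xi)),\qquad\beta_j(\xi)=e\bigl(\tfrac18\sgn\varphi''(x_j)\bigr)\frac{a_j(y_j(\xi))}{|H(y_j(\xi))|^{1/2}}.
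\]
We extend $\beta_j$ and $\beta_je(sg_j)$ by zero to smooth functions on $\R^m$.

\begin{lem}\label{lem:SP}
For $s\geq1$ and $\xi\in\Xi$, we have
\[
s^{m/2}I(s,\xi;a_j)=\beta_j(\xi)e(sg_j(\xi))+O(\eta^{-C}s^{-1}).
\]
\end{lem}

\begin{proof}
If $s\leq\eta^{-4}$, then both terms are $O(\eta^{-C})$ and there is nothing to prove. Otherwise, let $A=\varphi''(x_j)$ and $|A|=(A^2)^{1/2}$. We substitute
\[
x=x_j+\eta^2|A|^{-1/2}z,\qquad\Psi(z)=\eta^{-4}\bigl(\varphi_\xi(x)-\varphi_\xi(x_j)\bigr).
\]
The support of $a_j$ lies in $\{|z|\leq r_0\}$, for a fixed $r_0$. The linear part of the substitution has norm $O(\eta^{3/2})$, so the ball $\{|z|\leq3r_0\}$ is mapped into $V_j$. On this ball, the derivatives of $\Psi$ of order $k\geq3$ are $O(\eta^{3k/2-4})=O(\eta^{1/2})$. Since $\Psi''(0)=A|A|^{-1}$ is orthogonal, $\nabla\Psi$ differs there from an isometry by a map with Lipschitz constant at most $1/2$.

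If $\Psi$ has a critical point in $\{|z|\leq2r_0\}$, then that point corresponds to $y_j(\xi)$, and $\Psi$ lies in a fixed bounded set of smooth functions. We apply \eqref{e:SP} with frequency $s\eta^4$. The leading term is unchanged by the substitution, and the error is as claimed.

If there is no such critical point, then $\beta_j(\xi)=0$, and the contraction principle shows that $|\nabla\Psi|\geq r_0/2$ on $\{|z|\leq r_0\}$. The claim follows on integrating by parts $m+1$ times.
\end{proof}

\subsection{The decomposition}
For $\omega\in S^{n-1}$, define
\[
S(\omega)=\sum_{x\in\Sigma,\ \bn(x)=\pm\omega}|K(x)|^{-1/2}\in[0,\infty].
\]

\begin{prop}\label{prop:decomp}
Let $u\in C^\infty(\Sigma)$ be real. For each $\eta$, we can write $F_u=P_\eta+E_\eta$ on $\R^n\setminus\{0\}$ so that the following hold.
\begin{enumerate}
\item The function $P_\eta$ is a sum of $O(\eta^{-C})$ terms $b(\zeta)e(h(\zeta))$. Here $b$ is smooth and homogeneous of degree $0$, with $|b|+|\zeta||\nabla b|\lesssim\eta^{-C}$. The phase $h$ is real, smooth, and homogeneous of degree $1$ on an open cone that contains $B(\zeta,c\eta^2|\zeta|)$ for each $\zeta\in\supp b$. On this cone,
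\[
\|h''(\zeta)\|\gtrsim|\zeta|^{-1},\qquad\|h^{(k)}(\zeta)\|\lesssim\eta^{-C}|\zeta|^{1-k}\quad\text{for $k=5,6$.}
\]
\item We have $|P_\eta(\zeta)|\lesssim S(\zeta/|\zeta|)$.
\item Let $E^*_{\eta,T}(\omega)=\sup_{T\leq r\leq2T}|E_\eta(r\omega)|$. For $T\geq1$, $1\leq p\leq2$, and $\eps>0$, we have
\[
\|E^*_{\eta,T}\|_{L^p(S^{n-1})}\lesssim T^\eps\,\eta^{\frac1{2p}-\frac14}\,v(\eta)^{1/2}+\eta^{-C}T^{-1}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat one chart. For $\zeta$ as in \eqref{e:cone}, put
\[
b_j(\zeta)=(|\zeta|/s)^{m/2}\beta_j(\xi),\qquad h_j(\zeta)=sg_j(\xi),\qquad P_\eta(\zeta)=\sum_jb_j(\zeta)e(h_j(\zeta)).
\]
We set $P_\eta(-\zeta)=\overline{P_\eta(\zeta)}$, and $P_\eta=0$ elsewhere.

By Lemma \ref{lem:inverse} and the chain rule, the derivatives of $y_j$, $g_j$, and $\beta_j$ of order at most $6$ are $O(\eta^{-C})$, and $\Omega_j$ contains the $c\eta^2$-neighborhood of $\supp\beta_j$. Moreover, $\nabla g_j=-y_j$, so that $g_j''=-\varphi''(y_j)^{-1}$ has norm $\gtrsim1$. The Hessian of $h_j$ in the first $m$ variables is $s^{-1}g_j''$, and (1) follows. The normal to $\Sigma$ over $y_j(\xi)$ is parallel to $\zeta$, so (2) follows from $\sum|a_j|\leq|a|$.

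For (3), the frequencies outside the two cones contribute $O(T^{-1})$. Inside them, $s$ ranges over a bounded number of dyadic intervals of size comparable to $T$. Values $s<1$ occur only for bounded $T$, where the claim is trivial. By Lemma \ref{lem:SP}, it remains to estimate the supremum of $s^{m/2}|I(s,\xi;a^\flat)|$.

If $\xi\in\Xi\setminus B_\eta$, then $|\nabla\varphi_\xi|\geq\eta$ on $\supp a^\flat$. Integrating by parts $m+1$ times bounds the supremum by $O(\eta^{-C}T^{-1})$. On $B_\eta$, H\"older's inequality bounds its $L^p$ norm by $\vol(B_\eta)^{1/p-1/2}$ times its $L^2$ norm. We conclude by Lemma \ref{lem:Sard} and Proposition \ref{prop:max}.
\end{proof}

\section{Randol's maximal function}\label{sec:Randol}

In this section, we prove Theorem \ref{thmx:Randol} and show that its first part is sharp.

\subsection{Integrability}
Let $\mathcal N(\omega)$ be the number of $x\in\Sigma$ with $\bn(x)=\pm\omega$. Estimates of the following kind are due to Yomdin \cite{Yomdin2}; we include a proof.

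\begin{lem}\label{lem:N}
We have $\mathcal N\in L^q(S^{n-1})$ for every $q<\infty$.
\end{lem}

\begin{proof}
Fix a chart and $0<\eps<1$. By Lemma \ref{lem:Sard}, it suffices to show that, for $\xi\notin B_\eta$, the equation $\nabla\varphi(x)=\xi$ has $O(\eta^{-\eps})$ solutions in $\supp a$.

Each solution has $|H|>2\eta$. By Lemma \ref{lem:inverse}, the balls of radius $c\eta/3$ about the solutions are disjoint, $\nabla\varphi$ is a diffeomorphism on each, and $|\nabla\varphi-\xi|\gtrsim\eta^2$ on their boundaries.

Cover $\supp a$ by $O(\eta^{-\eps})$ cubes of side $\eta^{\eps/m}$. On the triple of each cube, $\nabla\varphi$ is within $O(\eta^3)$ of a polynomial map $G$ of degree at most $d=d(m,\eps)$. Choose a regular value $\xi'$ of $G$ with $|\xi'-\xi|\leq\eta^3$. By homotopy invariance of the degree, $G=\xi'$ has a solution in each of our balls whose center lies in the cube. By B\'ezout's theorem it has at most $d^m$ nondegenerate solutions. So each cube contains at most $d^m$ centers.
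\end{proof}

\begin{lem}\label{lem:S}
Let $q\geq2$, and suppose that $\int_{\{K\neq0\}}|K|^{1-q/2}\,d\sigma<\infty$. Then $S\in L^p(S^{n-1})$ for all $1\leq p<q$.
\end{lem}

\begin{proof}
The Gauss map has Jacobian $|K|$. By Sard's theorem and the area formula, the function $G(\omega)=\sum_{\bn(x)=\pm\omega}|K(x)|^{-q/2}$ is integrable. Since $S\leq\mathcal N^{1-1/q}G^{1/q}$, the claim follows from Lemma \ref{lem:N} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmx:Randol}]
By \eqref{e:div}, it suffices to estimate $\sup_{r\geq1}|F_u(r\omega)|$. Let $C$ be the exponent in Proposition \ref{prop:decomp}(3). For $T=1,2,4,\ldots$, put $\eta(T)=\eta_0T^{-1/(2C)}$ and $E^*_T=E^*_{\eta(T),T}$. By Proposition \ref{prop:decomp}(2),
\begin{equation}\label{e:sumT}
\sup_{r\geq1}|F_u(r\omega)|\lesssim S(\omega)+\sum_TE^*_T(\omega).
\end{equation}

(1) Let $p<2$. Lemma \ref{lem:S} with $q=2$ gives $S\in L^p$. Since $v(\eta)\lesssim1$ and $\frac1{2p}>\frac14$, Proposition \ref{prop:decomp}(3) with small $\eps$ bounds $\|E_T^*\|_p$ by a negative power of $T$. So the right side of \eqref{e:sumT} lies in $L^p$.

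(2) Near each point of $\Sigma$, in local coordinates, some iterated directional derivative of $K$ is nonzero. The one-variable sublevel set estimate and compactness give $v(\eta)\lesssim\eta^\beta$ for some $\beta>0$. Hence Lemma \ref{lem:S} applies with $q=2+\beta$. Also, Proposition \ref{prop:decomp}(3) now bounds $\|E^*_T\|_2$ by a negative power of $T$. On the other hand, $|E_\eta|\leq|F_u|+|P_\eta|$ shows that $\|E_T^*\|_\infty$ grows at most polynomially in $T$. By interpolation, $\|E^*_T\|_p$ is bounded by a negative power of $T$ for $p>2$ close to $2$, and we conclude by \eqref{e:sumT}.
\end{proof}

Every component of $\Sigma$ has a point with $K\neq0$, namely a point farthest from the origin. Hence the hypothesis of (2) holds when $\Sigma$ is analytic.

\subsection{Failure at the endpoint}

\begin{eg}\label{eg:sharp}
We construct a smooth domain $D\subseteq\R^2$ with $M_D\notin L^2$. Start from a smooth convex domain in the lower half-plane whose boundary contains $[0,1]\times\{0\}$ and has positive curvature elsewhere. Let $\beta(x)=\exp(-1/(x(1-x)))$ on $(0,1)$, extended by zero. For each $k\geq1$, replace the boundary over $[2^{-k},2^{1-k}]$ by $4^k$ adjacent translates of the graph of $c_k\beta(8^kx)$ over $[0,8^{-k}]$. If the constants $c_k>0$ are small and decrease quickly, the new boundary is smooth, and the new normals lie in a small arc $J$ about $(0,1)$.

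Let $S_+(\omega)=\sum_{\bn(x)=\omega}|K(x)|^{-1/2}$. For almost every $\omega\in J$, stationary phase and \eqref{e:div} give
\[
r^{3/2}\,\widehat{\one_D}(r\omega)=\frac i{2\pi}\sum_{\bn(x)=\pm\omega}(\omega\cdot\bn(x))\,|K(x)|^{-1/2}\,e\bigl(\epsilon_x/8-r\,x\cdot\omega\bigr)+o(1),
\]
where the sum is finite and $\epsilon_x=\pm1$. There is one point with $\bn(x)=-\omega$, and its term is uniformly bounded. By Dirichlet's approximation theorem, there are arbitrarily large $r$ for which all the numbers $r\,x\cdot\omega$ are as close to integers as we like. Since $e(\pm1/8)$ has real part $2^{-1/2}$, we obtain $S_+\lesssim M_D+1$ almost everywhere on $J$.

The $4^k$ bumps of the $k$-th group contribute equally to $S_+$. By the area formula, the integral over $J$ of $\sum_{\bn(x)=\omega}|K(x)|^{-1}$, with $x$ restricted to one bump, is the length of that bump, which is at least $8^{-k}$. Therefore
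\[
\int_JS_+^2\,d\omega\geq\sum_{k\geq1}16^k\cdot8^{-k}=\infty.
\]
\end{eg}

\section{Lattice points}\label{sec:lattice}

In this section, we prove Theorem \ref{thmx:lattice}. We rotate the lattice rather than the domain, so we put $L=\rho^{-1}\Z^n$, a self-dual lattice. We fix $\Lambda\geq1$, and let $\lambda$ and a smoothing parameter $N$ satisfy
\[
\Lambda\leq\lambda\leq2\Lambda,\qquad\Lambda^{1/3}\leq N\leq\Lambda.
\]

\subsection{Poisson summation}
We say that a smooth function $w$ on $\R^n\setminus\{0\}$ is a \emph{weight} if $|w(y)|+|y||\nabla w(y)|\lesssim(1+|y|)^{-n}$. For a function $F$ on $\R^n\setminus\{0\}$, we set
\[
W(w,F)=\sum_{\nu\in L\setminus\{0\}}|\nu|^{-\frac{n+1}2}\,w(\nu/N)\,F(\lambda\nu)\,e(-t\cdot\nu).
\]

\begin{lem}\label{lem:Poisson}
There are fixed rapidly decreasing weights $w_0,\ldots,w_n$ and real functions $u_0,\ldots,u_n\in C^\infty(\Sigma)$ such that
\[
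|R(\lambda,\rho,\rho t)|\lesssim\frac{\Lambda^m}N+\Lambda^{m/2}\sum_{l=0}^n|W(w_l,F_{u_l})|.
\]
\end{lem}

\begin{proof}
We must count the points of $L$ in $G=\lambda D+t$. Choose nonnegative $\psi,\theta\in C_c^\infty(\R^n)$, where $\psi$ has integral $1$ and support in the unit ball, and $\theta\geq1$ on $B(0,2)$. Write $\psi_N(x)=N^n\psi(Nx)$, and similarly for $\theta_N$.

The function $|\one_G-\one_G*\psi_N|$ is at most $1$, and it vanishes at $x$ unless $x$ is within $1/N$ of $\partial G$. In that case $\partial G\cap B(x,2/N)$ has area $\gtrsim N^{-m}$. Writing $\sigma_G$ for surface measure on $\partial G$, we conclude that
\[
|\one_G-\one_G*\psi_N|\lesssim N^{-1}\,\theta_N*\sigma_G.
\]
We sum over $L$ and apply Poisson summation to the two smooth functions $\one_G*\psi_N$ and $N^{-1}\theta_N*\sigma_G$. The zero frequency gives $\lambda^n\vol(D)$ and $O(\lambda^m/N)$, respectively. For the first function, by \eqref{e:div}, the other frequencies give
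\[
\frac i{2\pi}\lambda^{m/2}\sum_{l=1}^nW(w_l,F_{u_l}),\qquad w_l(y)=\frac{y_l}{|y|}\widehat\psi(y),\quad u_l=\bn_l.
\]
For the second, they give $\lambda^{m/2}W(w_0,F_{u_0})$, with $w_0(y)=|y|\widehat\theta(y)$ and $u_0=1$.
\end{proof}

\subsection{Cancellation in the nondegenerate part}
The following estimate holds for every rotation. As in the convex case \cite{Guo}, the saving comes from van der Corput's method.

\begin{lem}\label{lem:expsum}
For a weight $w$, we have $|W(w,P_\eta)|\lesssim\eta^{-C}N^{m/2}\Lambda^{-1/150}$.
\end{lem}

\begin{proof}
It suffices to treat one term $b\,e(h)$ of $P_\eta$. We write its sum as
\[
\sum_\nu f(\nu)\,e(\lambda h(\nu)-t\cdot\nu),\qquad f(\nu)=|\nu|^{-\frac{n+1}2}w(\nu/N)b(\nu),
\]
and we split it into dyadic shells $X\leq|\nu|<2X$. For $|\nu|$ comparable to $X$,
\begin{equation}\label{e:weight}
|f|+X|\nabla f|\lesssim\eta^{-C}X^{-\frac{n+1}2}(1+X/N)^{-n}.
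\end{equation}
The trivial bound for a shell is thus $\eta^{-C}X^{m/2}(1+X/N)^{-n}$. It follows that the shells with $X\leq\Lambda^{3/10}$ or $X\geq\Lambda^2$ contribute $O(\eta^{-C}N^{m/2}\Lambda^{-1/60})$ in total.

For the remaining shells it is enough to save a factor $\Lambda^{-1/150}$ over the trivial bound. Using a smooth dyadic partition of unity, which preserves \eqref{e:weight}, we may assume that $f$ is supported where $|\nu|$ is comparable to $X$.

Since $h''$ is homogeneous of degree $-1$, we have $h^{(5)}(\zeta)(\zeta,\zeta,\zeta,\cdot,\cdot)=-6h''(\zeta)$. Hence $\|h^{(5)}(\zeta)\|\gtrsim X^{-4}$ on $\supp f$. A form of degree five is determined by its values on $\{0,\ldots,5\}^n$. By equivalence of norms, for each $\zeta\in\supp f$ there is therefore a nonzero $q\in\rho^{-1}\{0,\ldots,5\}^n$ with
\begin{equation}\label{e:fifth}
X^{-4}\lesssim|\partial_q^5h(\zeta)|\lesssim\eta^{-C}X^{-4}.
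\end{equation}

Tile $\R^n$ by cubes of side $Y=c\eta^{C_1}X$. We take $C_1=C_1(n)$ large and $c$ small. By Proposition \ref{prop:decomp}(1), the function $h$ is then defined on each cube meeting $\supp f$, and \eqref{e:fifth} holds throughout that cube with a single $q$. If $Y<1$, then $\eta^{-C_1}\gtrsim\Lambda^{3/10}$ and the trivial bound suffices. Otherwise, the points of $L$ in each cube form $O(Y^{n-1})$ progressions with difference $q$, each of length $O(X)$. There are $O(\eta^{-C}X^{n-1})$ progressions in all.

On each progression, we apply \eqref{e:vdC} with $\tau$ comparable to $\Lambda X^{-4}$. Since $\Lambda^{3/10}\leq X\leq\Lambda^2$, every partial sum of $e(\lambda h(\nu)-t\cdot\nu)$ along it is
\[
\lesssim\eta^{-C}X\Bigl((\Lambda X^{-4})^{1/30}+X^{1/120}\Lambda^{-1/30}+X^{-1}\Bigr)\lesssim\eta^{-C}X\Lambda^{-1/150}.
\]
Partial summation with \eqref{e:weight} gives the required saving.
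\end{proof}

\subsection{Averaging over rotations}

\begin{proof}[Proof of Theorem \ref{thmx:lattice}]
Let $(w,u)$ be one of the pairs in Lemma \ref{lem:Poisson}, and decompose $F_u=P_\eta+E_\eta$. For all $\lambda\in[\Lambda,2\Lambda]$ and all $t$, we have
\[
|W(w,E_\eta)|\leq\sum_{k\in\Z^n\setminus\{0\}}|k|^{-\frac{n+1}2}\,|w(\rho^{-1}k/N)|\;E^*_{\eta,\Lambda|k|}\bigl(\rho^{-1}k/|k|\bigr).
\]
The right side does not depend on $\lambda$ or $t$. As $\rho$ ranges over $\SO(n)$, the vector $\rho^{-1}k/|k|$ is uniformly distributed on the sphere. By Proposition \ref{prop:decomp}(3) with $p=1$ and $\eps<1$, the right side has integral
\[
\lesssim\sum_{k\neq0}|k|^{-\frac{n+1}2}(1+|k|/N)^{-n}\Bigl((\Lambda|k|)^\eps\eta^{1/4}+\eta^{-C}\Lambda^{-1}\Bigr)\lesssim N^{m/2}\bigl(\Lambda^{2\eps}\eta^{1/4}+\eta^{-C}\Lambda^{-1}\bigr).
\]

Now fix $C=C(n)$ large enough for this estimate and for Lemma \ref{lem:expsum}, and put
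\[
\kappa=\frac1{300C},\qquad\eta=\eta_0\Lambda^{-\kappa},\qquad\eps=\frac\kappa{16},\qquad\gamma=\frac\kappa8.
\]
By Lemmas \ref{lem:Poisson} and \ref{lem:expsum}, there is a measurable function $G_\Lambda$ on $\SO(n)$ such that $|R(\lambda,\rho,t)|\leq G_\Lambda(\rho)$ for all $\lambda\in[\Lambda,2\Lambda]$ and $t\in\R^n$, and
\[
\|G_\Lambda\|_{L^1}\lesssim\frac{\Lambda^m}N+\Lambda^{m/2-\gamma}N^{m/2}.
\]
We choose $N=\Lambda^{(m+2\gamma)/(n+1)}$, which lies in $[\Lambda^{1/3},\Lambda]$ and makes the two terms equal. With $\delta=\gamma/(n+1)$, which depends only on $n$, we get
\[
\|G_\Lambda\|_{L^1}\lesssim\Lambda^{n-2+\frac2{n+1}-2\delta}.
\]
Hence
\[
C_D=\sum_{\Lambda=1,2,4,\ldots}\Lambda^{-(n-2+\frac2{n+1}-\delta)}\,G_\Lambda
\]
is integrable on $\SO(n)$, and it satisfies the inequality in the theorem.
\end{proof}

The ball shows that the exponent in Theorem \ref{thmx:lattice} cannot be lowered below $n-2$. This suggests the following.

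\begin{question}
Let $n\geq4$, and let $D\subseteq\R^n$ be a bounded domain with smooth boundary. Is $R(\lambda,\rho,0)=O(\lambda^{n-2+\eps})$ for almost every $\rho$ and every $\eps>0$?
\end{question}

\end{document}
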